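\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{\sc Theorem}
\newtheorem{lemm}{\sc Lemma}[section]
\newtheorem{rema}{\sc Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\QP}{Q_{\textup{P}}}

\title{Resistance Sparsifiers of Optimal Size via Penalized Mixing Proportions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\noindent{\bf Abstract:}
A resistance sparsifier of a weighted graph is a reweighted subgraph that reproduces the effective resistance of every pair of vertices within a factor $1\pm\eps$. We prove that every connected graph on $n$ vertices has one with $O(n/\eps)$ edges, and that this order is optimal for $1/n\le\eps\le 1/3$. Earlier constructions lose a power of $\log n$. We also determine the size of graphical spectral sketches, which reproduce any fixed Laplacian quadratic form with probability $1-\delta$. For small $\delta$ it is of exact order $n\min\{n,\eps^{-1}\sqrt{\log(1/\delta)},\eps^{-2}\}$. The Laplacian is treated as a finite mixture of its edges, and edges are removed by a penalty on the logarithms of the mixing proportions, a device from order selection in mixture regression. The upper bounds hold for arbitrary sums of positive semidefinite matrices. A deterministic descent algorithm computes the resistance sparsifier in polynomially many operations.
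\end{quotation}

\section{Introduction}\label{sec1}

Comparative studies often involve many treatments but measure them only two at a time. In a network meta-analysis, or in a design with blocks of size two, the $n$ treatments are the vertices of a graph. Each direct comparison is an edge, weighted by its precision. The variance of the best linear unbiased estimator of a treatment difference is then the effective resistance between the two vertices (Bailey and Cameron, 2009; R\"ucker, 2012). Suppose that effort may be moved from one comparison to another. How many distinct comparisons must be kept to reproduce all $n(n-1)/2$ variances within a factor $1\pm\eps$? A reweighted subgraph that does so is called an $\eps$-resistance sparsifier. A companion question asks for a random reweighted subgraph that reproduces any single Laplacian quadratic form, fixed in advance, with probability $1-\delta$. This is called a graphical spectral sketch.

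Both questions arose in the study of spectral sparsifiers, which reproduce all quadratic forms at once (Spielman and Teng, 2011; Spielman and Srivastava, 2011). Batson, Spielman and Srivastava (2012) removed the logarithmic factors from that problem and obtained $O(n/\eps^2)$ edges. Dinitz, Krauthgamer and Wagner (2015) showed that dense regular expanders have resistance sparsifiers with $n\eps^{-1}\operatorname{polylog}n$ edges, and conjectured the same for all graphs. Andoni et al.\ (2016) and Jambulapati and Sidford (2018) developed sketches that are data structures rather than graphs. Chu et al.\ (2018) proved the conjecture, and constructed graphical sketches, through short cycle decompositions. Jambulapati et al.\ (2025) and Lau, Wang and Zhou (2025) improved these constructions by discrepancy methods. All these bounds of order $n/\eps$ carry a power of $\log n$. To our knowledge, it has remained open whether that factor is needed.

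The logarithms have two sources. The graph is first cut into well-connected pieces, and each such decomposition has a logarithmic cost. A union bound is then taken over about $n^2$ pairs of vertices, although only about $n/\eps$ weights are available for adjustment. An optimal bound has to avoid both steps.

Our starting point is a method for a different selection problem. To choose the number of components of a mixture regression, Xu, Peng and Huang (2017), following Huang, Peng and Zhang (2017), begin with too many components and penalize $\sum_k\{\log(\eta+\pi_k)-\log\eta\}$, where the $\pi_k$ are the mixing proportions and $\eta$ is small. A Laplacian is a mixture of single-edge Laplacians, so the same penalty can be applied to its edges. We add it to a smooth measure of approximation error. Its curvature then forces half of the proportions to be exactly zero at every local minimizer, and no graph decomposition is needed. We avoid the union bound by a geometric lemma, which writes all pairwise differences of $n$ points in terms of reference directions of total squared length $O(n)$. Together these give resistance sparsifiers and sketches of optimal size.

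Section~\ref{sec2} sets out the model and the penalized criterion, and Section~\ref{sec3} states the general results. Section~\ref{sec4} gives the algorithm. Section~\ref{sec5} applies the results to graphs and supplies matching lower bounds. Section~\ref{sec6} lists what remains open. The proofs are in the Appendix.

\section{Reweighting mixtures of information matrices}\label{sec2}

\subsection{Model specification}

We write $|\cdot|$ for the Euclidean norm and $\|w\|_0$ for the number of nonzero coordinates of $w$. The operator norm, Frobenius norm and largest absolute entry of a matrix are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{\max}$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

Consider a linear model with parameter $\beta\in\R^d$ and $m$ experimental settings. Setting $e$ contributes an information matrix $N_e\succeq0$, and $N=\sum_eN_e$ is nonsingular. The targets are the contrasts $(f_i-f_j)^T\beta$, for given $f_1,\ldots,f_n\in\R^d$. Put
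\begin{equation}\label{white}
A_e=N^{-1/2}N_eN^{-1/2},\qquad z_i=N^{-1/2}f_i,\qquad M(w)=\sum_{e=1}^mw_eA_e .
\end{equation}
Let $\mathcal D=\{z_i-z_j:1\le i,j\le n\}$. The contrast that corresponds to $x\in\mathcal D$ is estimated with variance $|x|^2$. If the effort at setting $e$ is multiplied by $w_e\ge0$, the variance becomes $x^TM(w)^{-1}x$. We seek a sparse $w$ that changes none of these variances by much. We also allow side conditions $\sum_ew_eg_e=\sum_eg_e$ with given $g_e\in\R^n$, which can fix the total effort spent on each treatment.

\subsection{Penalized reweighting method}

Components are removed in stages. Suppose that $s$ components are open to change at the current stage. Write $B_1,\ldots,B_s$ for their matrices and $\gamma_1,\ldots,\gamma_s$ for their side vectors, with the current weights absorbed. The sum of the $B_e$ is the mixture $\sum_e\pi_e(sB_e)$ with equal proportions $\pi_e=1/s$. For new proportions $\pi$, put $w=s\pi$ and
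\[
\Delta(w)=\sum_{e=1}^s(w_e-1)B_e,\qquad
\mathcal W=\Big\{w\ge0:\ \sum_ew_e=s,\ \sum_e(w_e-1)\gamma_e=0\Big\}.
\]

The change $\Delta=\Delta(w)$ is measured by three losses. The first controls its operator norm:
\[
\Phi_1(w)=\min_{t>\|\Delta\|}\Big[t+\frac1s\big\{\tr(tI-\Delta)^{-1}+\tr(tI+\Delta)^{-1}\big\}\Big].
\]
The second controls the entries of $U^T\Delta U$, where the columns $u_k\in\R^d$ of $U$ are reference directions to be chosen later. Let $\mathcal R$ be the list of the nonzero vectors among $\pm(u_k^TB_eu_{k'})_{e=1}^s$, over all ordered pairs $(k,k')$ and both signs. Define
\[
\Phi_2(w)=\min_{t>\|U^T\Delta U\|_{\max}}\Big[t+\frac1s\sum_{r\in\mathcal R}\frac{|r|^2}{t-r^T(w-\one)}\Big],
\]
with $\Phi_2=0$ if $\mathcal R$ is empty. The third loss is needed only for sketches. Given $a>0$, $\ell>0$ and a probability measure $\mu$ on the unit sphere of $\R^d$, let
\[
\Phi_3(w)=\frac1\ell\log\int\cosh\big(\sqrt\ell\,x^T\Delta x/a\big)\,\mu(dx).
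\]
We minimize over $\mathcal W$ the penalized criterion
\begin{equation}\label{pen}
\QP(w)=\frac{\Phi_1(w)}{\sqrt a}+\frac{\Phi_2(w)}{a}+\Phi_3(w)+\lambda\sum_{e=1}^s\{\log(\eta+\pi_e)-\log\eta\},
\end{equation}
with $\eta=1/s$ and $\lambda=10^6/s$. The penalty then equals $\lambda\sum_e\log(1+w_e)$.

\begin{rema}\rm
The $L_1$ penalty is constant on $\mathcal W$ and cannot remove anything. The logarithmic penalty is nonnegative, has a bounded value at the starting point $w=\one$, and is strongly concave in every small proportion. Xu, Peng and Huang (2017) use its steep gradient near zero, whereas we use its curvature. The same function appears in sparse recovery (Cand\`es, Wakin and Boyd, 2008).
\end{rema}

\begin{rema}\rm
Several other ingredients are borrowed. The loss $\Phi_1$ is the barrier of Batson, Spielman and Srivastava (2012), in the form given by Allen-Zhu, Liao and Orecchia (2015). Bounding the curvature of such a function on a large subspace is the method of Pesenti and Vladu (2023) and Lau, Wang and Zhou (2025). Thinning in geometric stages follows Reis and Rothvoss (2020). The bound obtained from $\Phi_2$ is a form of the partial colouring bound of Spencer (1985) for the Koml\'os problem. The subspace used for $\Phi_3$ is that of Bansal, Jiang and Meka (2023).
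\end{rema}

\section{Theoretical properties}\label{sec3}

We first describe one stage and then the whole procedure. The following conditions are used.

\begin{enumerate}
\item[C1] The $d\times d$ matrices $A_1,\ldots,A_m$ are nonzero and positive semidefinite, and $\sum_eA_e=I$.
\item[C2] The vectors $z_1,\ldots,z_n\in\R^d$ and $g_1,\ldots,g_m\in\R^n$ are arbitrary, and $d\le n$.
\item[C3] At the current stage, $B_e\succeq0$, $\sum_eB_e\preceq2I$, $s\ge8(n+1)$, $d/s\le a$, and $\tr B_e+\tr(U^TB_eU)\le a$ for every $e$.
\end{enumerate}

Condition C1 is the normalization (\ref{white}). The inequality in C2 can always be arranged by repeating points. Condition C3 is not an assumption on the problem, because the procedure enforces it at every stage.

\begin{theo}\label{theo1}
Under C3, the criterion $\QP$ attains its minimum on $\mathcal W$, and every local minimizer $w$ has $\|w\|_0\le s/2$. Every $w\in\mathcal W$ with $\QP(w)\le\QP(\one)$ satisfies
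\begin{gather}
\|\Delta(w)\|\le10^6\sqrt a,\qquad \|U^T\Delta(w)U\|_{\max}\le10^6a,\label{stage1}\\
\int\cosh\big(\sqrt\ell\,x^T\Delta(w)x/a\big)\,\mu(dx)\le\exp(10^6\ell).\label{stage2}
\end{gather}
If $\Phi_3$ is deleted from (\ref{pen}), all assertions other than (\ref{stage2}) remain true.
\end{theo}

In the procedure, $a$ is of order $n/s$. The operator norm therefore changes by $O(\sqrt{n/s})$, but the entries of $U^T\Delta U$ change by only $O(n/s)$, however many there are. Repeating the stage with a suitable $U$ gives the main result.

\begin{theo}\label{theo2}
Assume C1 and C2, and let $\eps\in(0,1)$. There is $w\ge0$ with $\|w\|_0\le Cn/\eps$ and $\sum_ew_eg_e=\sum_eg_e$ such that $M=M(w)$ satisfies $\|M-I\|\le\sqrt\eps/2$ and
\[
|x^T(M-I)y|\le\eps|x||y|,\qquad |x^T(M^{-1}-I)y|\le\eps|x||y|\qquad\mbox{for all }x,y\in\mathcal D .
\]
\end{theo}

Theorem~\ref{theo2} preserves the covariances of the estimated contrasts as well as their variances. The next result also covers a direction that is unknown when the weights are drawn.

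\begin{theo}\label{theo3}
Assume C1 and C2, and let $\eps,\delta\in(0,1)$. There is a random vector $w\ge0$ with
\[
\|w\|_0\le Cn\eps^{-1}\sqrt{\log(2/\delta)}
\]
in every realization, such that $M=M(w)$ is always invertible and, for every fixed $x\in\R^d$,
\[
\mathrm P\big\{|x^T(M-I)x|\le\eps|x|^2\ \mbox{ and }\ |x^T(M^{-1}-I)x|\le\eps|x|^2\big\}\ge1-\delta .
\]
Every realization also satisfies the side conditions and the error bounds of Theorem~\ref{theo2}.
\end{theo}

\section{Implementation and tuning parameter selection}\label{sec4}

\subsection{Reference directions}\label{sec41}

Let $V_0$ be the set of distinct points among $z_1,\ldots,z_n$. We build sets $V_0\supset V_1\supset\cdots$ and a list $E_l$ of pairs at each level $l$. If $|V_l|\le200$, then $l$ is the last level and $E_l$ consists of all pairs of distinct points of $V_l$. Otherwise we proceed as follows.

\begin{enumerate}
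\item For $v\in V_l$, let $\mathcal N_l(v)$ consist of the $200$ points of $V_l$ nearest to $v$, including $v$, with ties broken arbitrarily. Let $\rho_l(v)$ be the largest distance from $v$ to a point of $\mathcal N_l(v)$.
\item Scan $V_l$ in nondecreasing order of $\rho_l$. If $\mathcal N_l(v)$ is disjoint from $\mathcal N_l(v')$ for all $v'$ already placed in $V_{l+1}$, place $v$ in $V_{l+1}$ and set $\varphi_l(v)=v$. If not, let $\varphi_l(v)$ be a point already placed whose neighbourhood meets $\mathcal N_l(v)$.
\item Let $E_l$ consist of the pairs $(v,v')$ with $v\in V_l$, $v'\ne v$ and $v'\in\mathcal N_l(v)\cup\{\varphi_l(v)\}$.
\end{enumerate}

The matrix $U$ has one column
\begin{equation}\label{column}
8\cdot10^{\,l}\,\frac{v-v'}{|v-v'|}
\end{equation}
for each level $l$ and each $(v,v')\in E_l$.

\begin{rema}\rm
Each level is a density net in the sense of Chan, Dinitz and Gupta (2006), and the hierarchy resembles that of Thorup and Zwick (2006). A path through level $l$ may be $5^l$ times too long, which would rule out an ordinary spanner of constant stretch. The factor $10^l$ in (\ref{column}) pays for this stretch. It is affordable because C3 limits only the total squared length of the columns, and the levels shrink by a factor $200$.
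\end{rema}

\subsection{Descent algorithm and choice of constants}\label{sec42}

Put $p=3\cdot10^4n$ and $S=9\cdot10^{14}p/\eps$, and start with all weights equal to one. Suppose that $m_k$ weights are nonzero at stage $k$. If $m_k\le S$, stop. Otherwise absorb the current weights into the matrices and side vectors. Select the $s=\lceil m_k/2\rceil$ surviving components with the smallest values of $\tr B_e+\tr(U^TB_eU)$, and set
\[
a=a_k=4p/m_k .
\]
Multiply their weights by a vector $w\in\mathcal W$ with $\|w\|_0\le s/2$ and $\QP(w)\le\QP(\one)$, and go to the next stage.

A global minimizer of $\QP$ is such a vector, but descent is enough to find one. Delete $\Phi_3$. For $w\in\mathcal W$, let $Q^w$ be the function obtained from $\QP$ by freezing the two auxiliary variables $t$ at their optimal values for $w$. Like the surrogate in an EM algorithm, $Q^w$ majorizes $\QP$ near $w$ and touches it at $w$. Define
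\[
\mathcal S_w=\Big\{h\in\R^s:\ h_e=0\mbox{ unless }0<w_e\le8,\ \ \sum_eh_e=0,\ \ \sum_eh_e\gamma_e=0\Big\}.
\]
Start at $w=\one$ and repeat the following while $\|w\|_0>s/2$. Take a unit vector $h\in\mathcal S_w$ that minimizes $h^T\nabla^2Q^w(w)h$, with its sign chosen so that $h^T\nabla Q^w(w)\le0$. Then replace $w$ by $w+\sigma h$, where $\sigma$ is the largest number not exceeding $c_0s^{-5/2}$ for which $w+\sigma h\ge0$.

\begin{theo}\label{theo4}
For a sufficiently small absolute constant $c_0$, each stage ends after $O(s^6)$ steps. The algorithm returns weights with the properties in Theorem~\ref{theo2}. It is deterministic, and it uses polynomially many arithmetic operations, square roots, symmetric eigendecompositions and solutions of monotone scalar equations, each taken to be exact.
\end{theo}

\section{Application to weighted graphs}\label{sec5}

Let $G$ be a graph on $n\ge2$ vertices with edge weights $\omega_e>0$, and let $\one_i$ be the indicator vector of vertex $i$. The Laplacian of $G$ is
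\[
L_G=\sum_{e=ij}\omega_e(\one_i-\one_j)(\one_i-\one_j)^T .
\]
If $G$ is connected, the effective resistance is $R^G_{ij}=(\one_i-\one_j)^TL_G^+(\one_i-\one_j)$, where $L_G^+$ is the pseudoinverse. A reweighted subgraph $H$ has edge weights $w_e\omega_e$ with $w_e\ge0$.

\begin{theo}\label{theo5}
\textup{(a)} For every connected $G$ and every $\eps\in(0,1)$, the algorithm of Section~\ref{sec4} finds a connected reweighted subgraph $H$ with at most $Cn/\eps$ edges such that
\[
(1-\eps)R^G_{ij}\le R^H_{ij}\le(1+\eps)R^G_{ij}\qquad\mbox{for all }i,j .
\]
Moreover, $H$ has the same weighted degrees as $G$, and $(1-\sqrt\eps)L_G\preceq L_H\preceq(1+\sqrt\eps)L_G$.

\textup{(b)} If $G$ is the complete graph with equal weights and $\eps\le1/3$, every connected weighted graph $H$ that satisfies the displayed inequalities has at least $\min\{n^2/32,\ n/(768\eps)\}$ edges.
\end{theo}

Thus resistance sparsifiers have worst-case size of exact order $\min\{n/\eps,n^2\}$. The bound conjectured by Dinitz, Krauthgamer and Wagner (2015) holds with no logarithmic factor. Those authors also studied lower bounds for the complete graph, and part (b) is included to show that part (a) is sharp.

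An $(\eps,\delta)$-sketch of $G$ is a random reweighted subgraph $H$ such that, for every fixed $x\in\R^n$,
\[
\mathrm P\big\{|x^TL_Hx-x^TL_Gx|>\eps\,x^TL_Gx\big\}\le\delta .
\]
Let $S(n,\eps,\delta)$ be the smallest integer such that every weighted graph on $n$ vertices has an $(\eps,\delta)$-sketch whose realizations have at most that many edges.

\begin{theo}\label{theo6}
Let $K=\min\{n,\ \eps^{-1}\sqrt{\log(1/\delta)},\ \eps^{-2}\}$. For all $n\ge2$, $\eps\in(0,1)$ and $0<\delta\le2^{-9}$,
\[
c\,nK\le S(n,\eps,\delta)\le C\,nK .
\]
\end{theo}

In particular, $O(n/\eps)$ edges suffice for any fixed failure probability.

\section{Conclusion}\label{sec6}

Penalizing the logarithms of mixing proportions, together with a weighted hierarchy of reference directions, determines the size of resistance sparsifiers and graphical spectral sketches up to absolute constants. The upper bounds use no property of graphs, so they apply to any linear experimental design.

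The improvement concerns size and not speed. Our algorithm is much slower than the fast constructions cited in Section~\ref{sec1}, its bit complexity has not been analysed, and its constants are too large for practical use. The distribution in Theorem~\ref{theo3} comes from a minimax argument, and we give no efficient way to sample from it. Whether the optimal sizes can be reached in nearly linear time remains open.

\appendix
\section*{Appendix}
\section{Proofs of Theorems}

We begin with a lemma on the curvature of the criterion. The minima that define $\Phi_1$ and $\Phi_2$ are attained at unique interior points, since the functions of $t$ are strictly convex and tend to infinity at both ends of their domains. Hence $Q^w$ is well defined, with or without $\Phi_3$. It is smooth near $w$, it satisfies $Q^w\ge\QP$ there, and $Q^w(w)=\QP(w)$.

\begin{lemm}\label{lem1}
Assume C3, and let $w\in\mathcal W$ have $\|w\|_0>s/2$. There is a unit vector $h\in\mathcal S_w$ with $h^T\nabla^2Q^w(w)h\le-3000/s$. This holds with or without $\Phi_3$.
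\end{lemm}

\noindent{\it Proof:} Put $\nu=s/24$ and $H=\sum_eh_eB_e$. We use the following fact repeatedly.

\begin{quote}
(F) A positive semidefinite form with trace at most $T$ on a Euclidean space is at most $(T/\nu)|h|^2$ on a subspace of codimension at most $\nu$.
\end{quote}

\noindent It holds because at most $\nu$ eigenvalues can exceed $T/\nu$.

{\it The first loss.} Let $R_\pm=(tI\mp\Delta(w))^{-1}$ at the optimal $t$. Stationarity in $t$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{trR}
\tr R_+^2+\tr R_-^2=s,\qquad \tr R_++\tr R_-\le\sqrt{2ds}.
\end{equation}
With $t$ frozen, the second derivative in the direction $h$ is the positive semidefinite form
\[
\Gamma_1(h)=\frac2s\sum_\pm\tr(R_\pm HR_\pm HR_\pm).
\]
Let $\alpha_e=\sum_\pm\tr(B_eR_\pm)$ and $\beta_e=\sum_\pm\tr(B_eR_\pm^2)$. For $X,Y\succeq0$ we have $\tr(XY)\le\tr X\tr Y$. Taking $X=B_e^{1/2}R_\pm B_e^{1/2}$ and $Y=B_e^{1/2}R_\pm^2B_e^{1/2}$ shows that the $e$th diagonal entry of $\Gamma_1$ is at most $2\alpha_e\beta_e/s$. By C3 and (\ref{trR}),
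\[
\sum_e\alpha_e\le2\sqrt{2ds},\qquad\sum_e\beta_e\le2s .
\]
Require $h_e=0$ at the at most $\nu$ indices with $\alpha_e>2\sqrt{2ds}/\nu$. On the remaining coordinates, $\Gamma_1$ has trace at most $8\sqrt{2ds}/\nu\le12s\sqrt a/\nu$. By (F),
\[
\Gamma_1(h)/\sqrt a\le12s|h|^2/\nu^2
\]
on a subspace of $\R^s$ of codimension at most $2\nu$.

{\it The second loss.} We may assume that $\mathcal R$ is not empty. Since $U^TB_eU\succeq0$,
\begin{equation}\label{rows}
\sum_{r\in\mathcal R}|r|^2=2\sum_e\|U^TB_eU\|_F^2\le2\sum_e\{\tr(U^TB_eU)\}^2\le2sa^2 .
\end{equation}
At the optimal $t$, let $\tau_r=t-r^T(w-\one)>0$ and $q_r=|r|^2/(s\tau_r^2)$. Stationarity gives $\sum_rq_r=1$. With $t$ frozen, the second derivative is
\[
\Gamma_2(h)=\frac2s\sum_r\frac{|r|^2(r^Th)^2}{\tau_r^3}=2\sqrt s\sum_rq_r^{3/2}\,\frac{(r^Th)^2}{|r|}.
\]
Require $r^Th=0$ for the at most $\nu$ members of $\mathcal R$ with $q_r>1/\nu$. By (\ref{rows}), the other terms have total trace at most
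\[
\frac{2\sqrt s}\nu\sum_rq_r^{1/2}|r|\le\frac{2\sqrt s}\nu\Big(\sum_r|r|^2\Big)^{1/2}\le\frac{3sa}\nu .
\]
By (F), $\Gamma_2(h)/a\le3s|h|^2/\nu^2$ on a subspace of codimension at most $2\nu$.

{\it The third loss.} Let $\xi(x)=(x^TB_ex)_{e=1}^s$. Differentiating twice and dropping a nonpositive term shows that the second derivative of $\Phi_3$ is at most
\[
\Gamma_3(h)=a^{-2}\int\{\xi(x)^Th\}^2\,\widetilde\mu(dx).
\]
Here $\widetilde\mu$ is the probability measure with density proportional to $\cosh(\sqrt\ell\,x^T\Delta(w)x/a)$ with respect to $\mu$. The form $h\mapsto\|H\|_F^2$ has trace $\sum_e\|B_e\|_F^2\le sa^2$. By (F), there is a subspace $\mathcal T$ of codimension at most $\nu$ on which
\[
\{\xi(x)^Th\}^2=(x^THx)^2\le\|H\|_F^2\le(sa^2/\nu)|h|^2
\]
for every unit vector $x$. The projection of $\xi(x)$ on $\mathcal T$ therefore has squared length at most $sa^2/\nu$, so $\Gamma_3$ has trace at most $s/\nu$ on $\mathcal T$. A second use of (F) gives $\Gamma_3(h)\le s|h|^2/\nu^2$ on a subspace of $\R^s$ of codimension at most $2\nu$.

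{\it The penalty.} The three subspaces intersect in a subspace of codimension at most $6\nu=s/4$. On it, the three losses together contribute at most $16s|h|^2/\nu^2=9216|h|^2/s$.

Since $\sum_ew_e=s$, at most $s/8$ coordinates of $w$ exceed $8$. Thus more than $3s/8$ coordinates lie in $(0,8]$, and
\[
\dim\mathcal S_w>3s/8-(n+1)\ge s/4 .
\]
So $\mathcal S_w$ contains a unit vector $h$ in the intersection. In this direction the penalty has second derivative
\[
-\lambda\sum_e\frac{h_e^2}{(1+w_e)^2}\le-\frac{10^6}{81s}.
\]
The lemma follows because $10^6/81-9216>3000$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{theo1}}

Shifting $t$ shows that $\Phi_1$ and $\Phi_2$ are Lipschitz in $w$. Hence $\QP$ is continuous, and it attains its minimum on the compact set $\mathcal W$.

Suppose that a local minimizer $w$ has $\|w\|_0>s/2$, and take $h$ from Lemma~\ref{lem1}. For small $|\sigma|$ we have $w+\sigma h\in\mathcal W$, and so
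\[
Q^w(w+\sigma h)\ge\QP(w+\sigma h)\ge\QP(w)=Q^w(w).
\]
This contradicts the negative second derivative at $\sigma=0$.

At $w=\one$ we have $\Phi_1=2\sqrt{2d/s}\le2\sqrt{2a}$ and $\Phi_3=0$. By (\ref{rows}), we also have $\Phi_2=2(\sum_r|r|^2/s)^{1/2}\le2\sqrt2\,a$. Therefore
\[
\QP(\one)\le4\sqrt2+10^6\log2<10^6 .
\]
All four terms of (\ref{pen}) are nonnegative, so each is below $10^6$ whenever $\QP(w)\le\QP(\one)$. Since $\Phi_1\ge\|\Delta\|$ and $\Phi_2\ge\|U^T\Delta U\|_{\max}$, the bounds (\ref{stage1}) and (\ref{stage2}) follow. \hfill$\Box$

\bigskip
For Theorem~\ref{theo2} we need the following property of the reference directions.

\begin{lemm}\label{lem2}
The matrix $U$ of Section~\ref{sec41} has at most $400n$ columns, and $\|U\|_F^2\le25600\,n$. Every $x\in\mathcal D$ can be written as $x=Ub$ with $\sum_k|b_k|\le|x|$.
\end{lemm}

\noindent{\it Proof:} The sets $\mathcal N_l(v)$, $v\in V_{l+1}$, are disjoint subsets of $V_l$ with $200$ points each. Hence $|V_l|\le200^{-l}n$ and $|E_l|\le200|V_l|\le200^{1-l}n$. This bounds the number of columns, and it gives
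\[
\|U\|_F^2\le\sum_{l\ge0}64\cdot100^l\cdot200^{1-l}n=25600\,n .
\]
The neighbourhoods of $v$ and $\varphi_l(v)$ meet, and $\rho_l(\varphi_l(v))\le\rho_l(v)$ by the order of the scan. Thus
\begin{equation}\label{parent}
|v-\varphi_l(v)|\le2\rho_l(v).
\end{equation}

Let $x=v_0-v_0'$ with $v_0,v_0'\in V_0$. Given $v_l,v_l'\in V_l$, stop if $l$ is the last level, if $v_l'\in\mathcal N_l(v_l)$, or if $v_l\in\mathcal N_l(v_l')$. Otherwise both $\rho_l(v_l)$ and $\rho_l(v_l')$ are at most $|v_l-v_l'|$, and we set $v_{l+1}=\varphi_l(v_l)$ and $v_{l+1}'=\varphi_l(v_l')$. By (\ref{parent}), each of the two points moves by at most $2|v_l-v_l'|$. It follows by induction that $|v_l-v_l'|\le5^l|x|$.

If we stop at level $l_*$, then
\[
x=\sum_{l<l_*}\big\{(v_l-v_{l+1})-(v_l'-v_{l+1}')\big\}+(v_{l_*}-v_{l_*}').
\]
Each nonzero difference at level $l$ is a multiple of a column (\ref{column}) of that level. The differences at level $l$ have total length at most $4\cdot5^l|x|$. The absolute coefficients therefore sum to at most
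\[
\sum_{l\ge0}\frac{4\cdot5^l|x|}{8\cdot10^l}=|x| .
\]
This proves the lemma. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{theo2}}

Run the stages of Section~\ref{sec42}, using a global minimizer of $\QP$ at each stage. Fix $\mu$ and $\ell$ arbitrarily and keep $\Phi_3$ in the criterion, since this will be needed for Theorem~\ref{theo3}. Let $M_k$ be the weighted sum at the start of stage $k$, so that $M_0=I$.

Suppose that $M_k\preceq2I$ and $m_k>S$. By Lemma~\ref{lem2}, the values $\tr B_e+\tr(U^TB_eU)$ of the $m_k$ surviving components sum to at most
\[
2(d+\|U\|_F^2)\le2p .
\]
Fewer than $m_k/2$ of them exceed $a_k=4p/m_k$, so none of the $s$ selected values does. Also $s\ge S/2\ge8(n+1)$ and $d/s\le2p/m_k\le a_k$. Thus C3 holds. By Theorem~\ref{theo1}, the change $\Delta_k=M_{k+1}-M_k$ satisfies (\ref{stage1}) and (\ref{stage2}) with $a=a_k$, and
\[
m_{k+1}\le m_k-s/2\le3m_k/4 .
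\]

Every executed stage has $m_k>S$. Summing geometric series backwards from any executed stage gives
\begin{equation}\label{geom}
\sum_k\sqrt{a_k}\le15\sqrt{p/S}=\frac{\sqrt\eps}{2\cdot10^6},\qquad
\sum_ka_k\le\frac{16p}S\le\frac\eps{2\cdot10^6}.
\end{equation}
The first bound and (\ref{stage1}) give $\|M_{k+1}-I\|\le\sqrt\eps/2$. Hence $M_{k+1}\preceq2I$, and the induction continues.

The procedure ends with at most $S=Cn/\eps$ nonzero weights, and each stage preserves the side conditions. By (\ref{stage1}) and (\ref{geom}), the final matrix $M=I+\Delta$ satisfies
\begin{equation}\label{final}
\|\Delta\|\le\sqrt\eps/2,\qquad\|U^T\Delta U\|_{\max}\le\eps/2 .
\end{equation}
Lemma~\ref{lem2} now gives $|x^T\Delta y|\le\eps|x||y|/2$ for all $x,y\in\mathcal D$.

To pass to the inverse we use a second-order expansion, as do Jambulapati and Sidford (2018) and Chu et al.\ (2018):
\begin{equation}\label{inverse}
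M^{-1}-I=-\Delta+\Delta M^{-1}\Delta,\qquad\|\Delta M^{-1}\Delta\|\le2\|\Delta\|^2\le\eps/2 .
\end{equation}
Hence $|x^T(M^{-1}-I)y|\le\eps|x||y|$ for all $x,y\in\mathcal D$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{theo3}}

Put $\ell=\log(2/\delta)$ and $\eps'=\eps/(2\sqrt\ell)$, so that $\eps'<\eps$. Run the preceding construction with $\eps'$ in place of $\eps$. Let $\bar a=\eps'/(2\cdot10^6)$. By (\ref{geom}), $x^T\Delta x/\bar a$ is a convex combination of zero and the numbers $x^T\Delta_kx/a_k$, with weight $a_k/\bar a$ on the $k$th of these. Define
\[
F(w,x)=\cosh\big\{\sqrt\ell\,x^T(M(w)-I)x/\bar a\big\}.
\]
By the convexity of $\cosh$ and (\ref{stage2}), the final weights satisfy $\int F(w,x)\mu(dx)\le\exp(10^6\ell)$.

Let $\mathcal K$ be the set of $w\ge0$ that have at most $9\cdot10^{14}p/\eps'$ nonzero coordinates, obey the side conditions, and satisfy (\ref{final}) with $\eps'$. It is closed. It is also bounded, because $w_eA_e\preceq2I$ and $A_e\ne0$. We have shown that for every $\mu$, some $w\in\mathcal K$ has $\int F(w,x)\mu(dx)\le\exp(10^6\ell)$.

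A zero-sum game with compact metric strategy sets and a continuous payoff has a value and optimal mixed strategies (Glicksberg, 1952). Hence there is a random $w\in\mathcal K$ such that $\mathrm EF(w,x)\le\exp(10^6\ell)$ for every unit vector $x$. Since $\cosh y\ge e^{|y|}/2$, Markov's inequality gives
\[
\mathrm P\big\{|x^T(M-I)x|>\eps'\sqrt\ell\big\}\le2\exp(10^6\ell-2\cdot10^6\ell)\le2e^{-\ell}=\delta .
\]
Outside this event, $|x^T(M-I)x|\le\eps/2$, and (\ref{inverse}) gives
\[
|x^T(M^{-1}-I)x|\le\eps/2+\eps'/2\le\eps .
\]
The last assertion of the theorem follows from (\ref{final}), as in the preceding proof. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{theo4}}

Consider one step, and let $\psi(\sigma)=Q^w(w+\sigma h)$. Then $\psi'(0)\le0$, and $\psi''(0)\le-3000/s$ by Lemma~\ref{lem1}. We bound $\psi'''$ for $0\le\sigma\le1/(4\sqrt s)$ with $w+\sigma h\ge0$, in the notation of that lemma.

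Since $|h_e|\le1$, we have $\|H\|\le2$. By (\ref{trR}), $\|R_\pm\|\le\sqrt s$. The frozen value of $t$ therefore stays admissible, and the resolvents along the step satisfy $R_\pm(\sigma)\preceq2R_\pm$. The third derivative of the frozen first loss is at most
\[
\frac6s\sum_\pm\tr R_\pm(\sigma)\,\big\|R_\pm(\sigma)^{1/2}HR_\pm(\sigma)^{1/2}\big\|^3
\le\frac6s\cdot2\sqrt{2ds}\,(4\sqrt s)^3\le C\sqrt a\,s^{3/2}
\]
in absolute value.

For the second loss, $q_r\le1$ gives $|r|\le\sqrt s\,\tau_r$. Each denominator therefore stays above $\tau_r/2$, and by (\ref{rows}) the third derivative is at most
\[
\frac{96}s\sum_r\frac{|r|^5}{\tau_r^4}\le96s^{3/2}\cdot\frac1{\sqrt s}\sum_rq_r^{1/2}|r|\le Ca\,s^{3/2}
\]
in absolute value. The third derivative of the penalty is at most $2\lambda$ in absolute value. Thus $|\psi'''|\le Cs^{3/2}$.

If $c_0$ is small enough, Taylor's formula gives
\[
\QP(w+\sigma h)\le\psi(\sigma)\le\QP(w)-1000\sigma^2/s
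\]
for the step taken. The criterion never increases and lies in $[0,10^6]$. A step of full length lowers it by at least $1000c_0^2s^{-6}$, so there are $O(s^6)$ such steps. A shorter step creates a new zero coordinate, which then remains zero, so there are at most $s$ of those.

Each stage thus ends with $\|w\|_0\le s/2$ and $\QP(w)\le\QP(\one)$. By Theorem~\ref{theo1}, (\ref{stage1}) holds, and the proof of Theorem~\ref{theo2} applies. There are $O(\log m)$ stages, and $\mathcal R$ has $O(n^2)$ members. Each step solves the two monotone stationarity equations for $t$ and performs linear algebra of polynomial size. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{theo5}}

(a) Write $L=L_G$ and $L^{+/2}=(L^+)^{1/2}$, and work on the range of $L$, which has dimension $d=n-1$. For an edge $e=ij$, put
\[
A_e=\omega_eL^{+/2}(\one_i-\one_j)(\one_i-\one_j)^TL^{+/2},\qquad g_e=\omega_e(\one_i+\one_j),
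\]
and let $z_i=L^{+/2}\one_i$. Conditions C1 and C2 hold, and $L_H=L^{1/2}M(w)L^{1/2}$. When $M(w)$ is invertible, $H$ is connected and
\[
R^G_{ij}=|z_i-z_j|^2,\qquad R^H_{ij}=(z_i-z_j)^TM(w)^{-1}(z_i-z_j).
\]
The side conditions say that the weighted degrees agree. Now apply Theorems~\ref{theo2} and~\ref{theo4}.

(b) Let $H$ have $m$ edges with weights $\omega_{ij}$, and write $L=L_H$. We may assume $m\le n^2/32$. Rescale the weights so that the smallest resistance between distinct vertices is $2$. The largest is then at most $2(1+\eps)/(1-\eps)\le2(1+3\eps)\le4$. We use the identities
\[
\sum_{e=ij}\omega_{ij}R^H_{ij}=\tr(LL^+)=n-1,\qquad\sum_{i<j}R^H_{ij}=n\tr L^+ .
\]
They give $\tr L\le n-1$ and $\tr L^+\le(n-1)(1+3\eps)$. Hence $X=L^{1/2}-L^{+/2}$ satisfies
\[
\|X\|_F^2=\tr L+\tr L^+-2(n-1)\le3\eps n .
\]

Let $d_i$ be the weighted degree of vertex $i$, and let $k_i$ be its number of neighbours. Since $R^H_{ij}\ge1/d_i$ for $j\ne i$, we have $d_i\ge1/4$. The set $V'=\{i:k_i\le4m/n\}$ has at least $n/2$ elements. Define $Y_{ij}=-1/d_i$ if $i\in V'$ and $j$ is adjacent to $i$, and $Y_{ij}=0$ otherwise. We have $L^{1/2}X=L-I+\one\one^T/n$, and so
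\[
\tr(Y^TL^{1/2}X)=\sum_{i\in V'}\Big(1-\frac{k_i}{nd_i}\Big)\ge|V'|\Big(1-\frac{16m}{n^2}\Big)\ge\frac{|V'|}2 .
\]
On the other hand, $L\preceq2\operatorname{diag}(d_i)$ gives
\[
\|L^{1/2}Y\|_F^2\le2\sum_{i\in V'}\frac{k_i}{d_i}\le\frac{32m|V'|}n .
\]
By the Cauchy--Schwarz inequality, $|V'|^2/4\le96\eps m|V'|$. Therefore $m\ge n/(768\eps)$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{theo6}}

{\it Upper bound.} Define $A_e$ on the range of $L_G$ as in the preceding proof. This does not require $G$ to be connected. Theorem~\ref{theo3}, applied to the vector $L_G^{1/2}x$, gives $Cn\eps^{-1}\sqrt{\log(1/\delta)}$ edges. Theorem~\ref{theo2} with $\eps^2$ in place of $\eps$ gives $Cn\eps^{-2}$ edges. The graph itself has fewer than $n^2$ edges.

{\it Lower bound.} Let $k=\lfloor2^{-17}K\rfloor$. If $k<8$, take $G$ to be a path. A sketch that omits an edge fails on the indicator of the corresponding cut. Each edge is therefore present with probability at least $1-\delta$, which suffices because $K<2^{20}$.

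Now let $k\ge8$, and put $q=\lfloor(128\eps k)^2\rfloor+1$. By the definition of $K$, the number $(128\eps k)^2$ is at most $k/8$ and at most $2^{-20}\log(1/\delta)$. Hence
\begin{equation}\label{choice}
q\le k/4,\qquad k\sqrt q/128>\eps k^2,\qquad2^{-q-7}>\delta .
\end{equation}
Let $G$ consist of $J=\lfloor n/(2k)\rfloor$ disjoint copies of the complete bipartite graph $K_{k,k}$ with unit weights, together with isolated vertices. Fix a reweighted subgraph $H$ with at most $Jk^2/4$ edges. At least half of the copies keep at most $k^2/2$ edges. Call these copies thin.

Choose a copy uniformly at random. Put independent uniform sign vectors $x'$ and $x''$ on its two sides and zeros elsewhere. Call the result $x$, and let $x^-$ be obtained from $x$ by changing the sign of $x'$. Let $Z$ be the $k\times k$ matrix of the weights of $H$ on this copy, with one subtracted from each entry. Then
\[
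(x^-)^T(L_H-L_G)x^--x^T(L_H-L_G)x=4x'^TZx'',\qquad x^TL_Gx+(x^-)^TL_Gx^-=4k^2 .
\]
So $H$ fails on $x$ or on $x^-$ whenever $x'^TZx''>\eps k^2$.

In a thin copy, at least $k^2/2$ entries of $Z$ equal $-1$. Each row has at most $k\le k^2/(4q)$ of them. The rows can therefore be split greedily into $q$ groups $I_1,\ldots,I_q$, each containing at least $k^2/(4q)$ such entries. Put
\[
Y_j=\sum_{i\in I_j}x_i'(Zx'')_i,\qquad\mbox{so that}\qquad\mathrm EY_j^2\ge\frac{k^2}{4q}.
\]
A linear form in independent signs has fourth moment at most three times its squared second moment. Applying this to $x'$, and then to $x''$ with Minkowski's inequality, gives $\mathrm EY_j^4\le9(\mathrm EY_j^2)^2$. By the Paley--Zygmund inequality,
\[
\mathrm P\{|Y_j|\ge k/(4\sqrt q)\}\ge1/16 .
\]
The number of such $j$ is at most $q$ and has mean at least $q/16$. It is therefore at least $q/32$ with probability at least $1/32$, and in that case $\sum_j|Y_j|\ge k\sqrt q/128$.

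Changing the sign of $x'$ on $I_j$ changes the sign of $Y_j$ alone. So, given $|Y_1|,\ldots,|Y_q|$, all $Y_j$ are nonnegative with probability at least $2^{-q}$. By (\ref{choice}), $x'^TZx''=\sum_jY_j>\eps k^2$ with probability at least $2^{-q-5}$ in a thin copy.

The chosen copy is thin with probability at least $1/2$, and $x$ and $x^-$ have the same law. Thus $H$ fails on $x$ with probability at least $2^{-q-7}>\delta$. The law of $x$ does not depend on $H$. By Fubini's theorem, any random $H$ with at most $Jk^2/4$ edges fails on some fixed vector with probability above $\delta$. Hence
\[
S(n,\eps,\delta)>Jk^2/4\ge nk/16\ge c\,nK .
\]
This completes the proof. \hfill$\Box$

\end{document}
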